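\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,bbm,enumitem}
\usepackage[a4paper]{geometry}
\usepackage[normalem]{ulem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\setlist[enumerate]{label=\textit{\roman*.)}}

\newcommand{\CC}{\mathbbm{C}}
\newcommand{\NN}{\mathbbm{N}}
\newcommand{\Unit}{\mathbbm{1}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Herm}{\mathrm{H}}
\newcommand{\Hilb}{\mathfrak{H}}
\newcommand{\Lin}{\mathfrak{L}}
\newcommand{\JK}{\mathsf{K}}
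\newcommand{\JH}{\mathsf{H}}
\newcommand{\neu}[1]{\uline{#1}}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\alg}{alg}
\DeclareMathOperator{\lin}{span}
\DeclareMathOperator{\GK}{GKdim}

\title{The Kurosh Problem for Ordered $^*$-Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  This article shows that an infinite-dimensional ordered $^*$-algebra can be finitely generated
  and still contain inverses of coercive elements, square roots and absolute values.
  In countable dimension, such inverses or roots exist if and only if all elements are algebraic,
  so this is the Kurosh problem in the presence of an order.
  Three projections on a Hilbert space are constructed that generate a simple, infinite-dimensional
  $^*$-algebra of Gelfand--Kirillov dimension $2$ in which every element is algebraic.
  Neither the number of projections nor the Gelfand--Kirillov dimension can be lowered.
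  This gives a negative answer to Mori's question whether regular $^*$-algebras of bounded operators
  are locally finite-dimensional. It also solves the Kurosh problem for algebras of polynomially
  bounded growth over the uncountable field $\CC$, and it yields a finitely generated complex
  nil algebra of Gelfand--Kirillov dimension $2$. The construction is explicit and elementary.
\end{abstract}

\section{Introduction}
An ordered $^*$-algebra is convenient to work with if its coercive elements are invertible,
its positive elements have square roots, and its commuting Hermitian elements have suprema and infima.
Sch\"otz \cite[Thm.~7.1]{schoetz} proved that, suitably formulated, these requirements are equivalent
for uniformly complete Archimedean ordered $^*$-algebras. The resulting class of \textit{Su}$^*$-algebras
contains all $C^*$-algebras and admits a continuous calculus \cite{schoetz:calculus}.
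In this theory, as for $C^*$-algebras, inverses and roots are produced as limits.

The $^*$-algebras of real algebraic geometry and many algebras of observables, on the other hand,
are finitely generated. They usually lack inverses and roots, and one has to enlarge them by some analytic
procedure. It is natural to ask whether this is unavoidable:
Is every finitely generated Archimedean ordered $^*$-algebra that contains the inverses of its coercive elements
finite-dimensional? By a counting argument of Amitsur \cite{amitsur}, all elements of such an algebra are algebraic.
So this is a case of the problem of Kurosh, whether finitely generated algebraic algebras are finite-dimensional.
The same algebras occur in the work of Mori \cite{mori} on von Neumann regular $^*$-algebras of bounded operators,
called $R^*$-algebras, which are a non-commutative version of Boolean algebras.
Mori asked whether all of them are locally finite-dimensional \cite[Question~9.1]{mori}.
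A counterexample was proposed in \cite{herrmann}, but that algebra contains the unilateral shift $s$,
and it cannot be regular because $\Unit-s$ does not have closed range.

Without an order, the Kurosh problem has a positive answer for algebras with a polynomial identity
\cite{kaplansky} and a negative one in general, due to the nil algebras of Golod \cite{golod}.
Primitive counterexamples were given by Bell and Small \cite{bell.small}, and a recent preprint \cite{openai}
gives a countable division ring. Over countable fields, Lenagan and Smoktunowicz \cite{ls} constructed
infinite-dimensional nil algebras of finite Gelfand--Kirillov dimension, and the bound on this dimension was
lowered to $3$ in \cite{lsy}. These two constructions enumerate the elements of the algebra.
Over uncountable fields, Bell and Young \cite{bell.young} reached growth below any prescribed superpolynomial bound,
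and as far as we are aware, no counterexample of finite Gelfand--Kirillov dimension has been given there.
None of this settles the ordered case: An Archimedean ordered $^*$-algebra has no non-zero nil ideals,
and the only algebraic division algebra over $\CC$ is $\CC$.

The main Theorem~\ref{theorem:main} answers both questions in the negative. There are three projections
$P_1,P_2,P_3$ on a Hilbert space such that every polynomial in $P_1,P_2,P_3$ is algebraic, while the
$^*$-algebra they generate is infinite-dimensional and simple and has Gelfand--Kirillov dimension $2$.
With the operator order, this algebra has all six properties listed in \cite[Thm.~7.1]{schoetz}.
Two projections or a smaller Gelfand--Kirillov dimension would force it to be finite-dimensional.
The augmentation ideal of its associated graded algebra is a nil algebra of Gelfand--Kirillov dimension $2$ over $\CC$.

The projections are obtained by composing finite-dimensional pieces, called junctions, each of which has three
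distinguished vectors. The decisive step is to construct, for every $n$, a junction in which these vectors
are connected by the projections, but not by any power of a linear pencil with $n\times n$ coefficients.
One such junction takes care of all the uncountably many polynomials up to a given degree, and its size does
not depend on the pieces that were used before it. Several ingredients have well-known precursors.
The recursion is modelled on the generators of the Grigorchuk group \cite{grigorchuk} and of the associated
self-similar algebras \cite{bartholdi}. Imposing algebraicity scale by scale while controlling the growth
is the strategy of \cite{ls}. The passage from polynomials to pencils is Higman's linearization \cite{higman},
and anticommuting variables as a source of matrix identities appear in Rosset's proof of the
Amitsur--Levitzki theorem \cite{rosset}.

Notation and the results quoted from the literature are collected in Section~\ref{sec:preliminaries}.
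Section~\ref{sec:countable} relates inverses and square roots to algebraicity in countable dimension.
Junctions and their composition are examined in Section~\ref{sec:junctions}, and the required junctions
are built from Clifford algebras in Section~\ref{sec:clifford}. These are assembled in
Section~\ref{sec:main} to prove the main theorem. Its consequences for regular, nil and Jordan algebras
are drawn in Section~\ref{sec:consequences}.

\section{Preliminaries} \label{sec:preliminaries}
Write $\NN=\{1,2,3,\dots\}$ and $\NN_0=\NN\cup\{0\}$. Unless stated otherwise, algebras are complex and
associative and have a unit $\Unit$. A \neu{projection} in a $^*$-algebra is a Hermitian idempotent.
The commutant of a subset $S$ is $S'$.

The terminology for ordered $^*$-algebras is that of \cite{schoetz}. An \neu{ordered $^*$-algebra} is a
$^*$-algebra $\A$ with a translation-invariant partial order on its Hermitian part $\A_\Herm$ such that
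$\Unit\ge0$ and $d^*a\,d\ge0$ for all $a\ge 0$ and $d\in\A$. It is \neu{Archimedean} if $a\le0$ whenever
$a\le\epsilon b$ for some $b\in\A_\Herm$ and all $\epsilon\in{]0,\infty[}$. It is \neu{uniformly bounded} if
every $a^*a$ lies below a multiple of $\Unit$, and in the Archimedean case the order then defines a $C^*$-norm.
An element $a\in\A_\Herm$ is \neu{coercive} if $a\ge\epsilon\Unit$ for some $\epsilon\in{]0,\infty[}$,
and $\A$ is \neu{symmetric} if all coercive elements are invertible. It is \neu{radical} if $ab\ge0$ implies
$b\ge0$ for commuting $a,b\in\A_\Herm$ with $a$ coercive. A \neu{square root} of $a\ge0$ is a positive
$b\in\{a\}''$ with $b^2=a$. A \neu{$\Phi^*$-algebra} is a radical Archimedean ordered $^*$-algebra in which
every $a\in\A_\Herm$ has an absolute value, i.e.\ a positive $|a|\in\{a\}''$ with $|a|^2=a^2$.
Commuting $a,b\in\A_\Herm$ then have the supremum and infimum $(a+b\pm|a-b|)/2$ in $\{a,b\}'\cap\A_\Herm$.
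The following holds in every Archimedean ordered $^*$-algebra $\A$:
\begin{itemize}
  \item Nilpotent Hermitian elements vanish, and $a^*a=0$ implies $a=0$ \cite[Props.~3.9, 3.13]{schoetz}.
  \item If $\A$ is symmetric, then it is radical \cite[Prop.~4.8]{schoetz}.
  \item If $\A$ is radical and all positive elements have square roots, then $\A$ is a $\Phi^*$-algebra
    and admits no other order as an ordered $^*$-algebra \cite[Props.~6.2, 6.3]{schoetz}.
\end{itemize}

An element of an algebra $\A$ is \neu{algebraic} if it is a root of a non-zero complex polynomial, and $\A$ is
\neu{regular} if for every $a\in\A$ there is $b\in\A$ with $aba=a$. Given finitely many generators of $\A$,
let $\A_T$ be the span of all products of at most $T$ of them. The \neu{Gelfand--Kirillov dimension}
\begin{equation}
  \GK\A\coloneqq\limsup_{T\to\infty}\frac{\log\dim\A_T}{\log T}
\end{equation}
does not depend on the generators. A finitely generated algebra with $\GK\A<2$ has $\GK\A\le1$ by Bergman's gap
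theorem \cite[Thm.~2.5]{krause.lenagan}, and then it satisfies a polynomial identity \cite{ssw}.
A finitely generated algebra with a polynomial identity in which all elements are algebraic is
finite-dimensional \cite{kaplansky}.

The $^*$-algebra of bounded operators on a Hilbert space $\Hilb$ is $\Lin(\Hilb)$. With the operator order,
its unital $^*$-subalgebras are Archimedean ordered $^*$-algebras. A vector $\xi\in\Hilb$ is regarded
as a map $\CC\to\Hilb$, so $\xi^*\eta$ is the inner product and $\xi\eta^*$ has rank at most one.
Identity operators on tensor factors are often suppressed. For example, if $x\in\Lin(K\otimes\Hilb)$ and
$\xi,\eta\in K$, then $\xi^*x\,\eta$ is an operator on $\Hilb$, called an \neu{entry} of $x$.
The standard basis and matrix units of $\CC^2$ and $\CC^3$ are $\varepsilon_\alpha$ and $E_{\alpha\beta}$.
If $V$ is an isometry and $L$, $M$ are operators on its target and its domain with $\|L\|+\|M\|<1$,
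then the Neumann series gives, with $G\coloneqq(\Unit-L)^{-1}$ and $\Gamma\coloneqq V^*GV$,
\begin{align}
  (\Unit-L-VMV^*)^{-1}&=G+GVM(\Unit-\Gamma M)^{-1}V^*G\,, \label{eq:resolvent}\\
  V^*(\Unit-L-VMV^*)^{-1}V&=(\Unit-\Gamma M)^{-1}\Gamma\,. \label{eq:compressed}
\end{align}

\section{Ordered $^*$-Algebras of Countable Dimension} \label{sec:countable}
Every finitely generated algebra has at most countable dimension. This section shows that the question from
the introduction is indeed a Kurosh problem. The arguments are standard; see \cite{amitsur} and, for
algebras of bounded operators, \cite{mori}.

\begin{lemma} \label{lemma:spectral}
  Let $\A$ be an Archimedean ordered $^*$-algebra and $a\in\A_\Herm$ algebraic. Then $a=\sum_{k=1}^r\lambda_ke_k$
  with real $\lambda_k$ and non-zero, pairwise orthogonal projections $e_k\in\CC[a]$ whose sum is $\Unit$.
  For real $\mu$ one has $a\ge\mu\Unit$ if and only if $\lambda_k\ge\mu$ for all $k$.
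\end{lemma}
\begin{proof}
  If $x\in\CC[a]$ is nilpotent, then so is $x^*x$, hence $x=0$. The finite-dimensional commutative algebra
  $\CC[a]$ is therefore spanned by its minimal idempotents $e_1,\dots,e_r$. The involution permutes these,
  and $e_k^*e_k\neq0$ forces $e_k^*=e_k$. The last claim follows from $e_k=e_k^*e_k\ge0$ and
  $e_k(a-\mu\Unit)e_k=(\lambda_k-\mu)e_k$.
\end{proof}

\begin{proposition} \label{proposition:equivalence}
  For an Archimedean ordered $^*$-algebra $\A$ of at most countable dimension, the following are equivalent:
  \begin{enumerate}
    \item $a\pm\I\Unit$ is invertible for all $a\in\A_\Herm$. \label{eqv:i}
    \item $\A$ is symmetric. \label{eqv:sym}
    \item $\A$ is radical and all positive elements have square roots. \label{eqv:sqrt}
    \item $\A$ is regular. \label{eqv:reg}
    \item All Hermitian elements of $\A$ are algebraic. \label{eqv:herm}
    \item All elements of $\A$ are algebraic. \label{eqv:alg}
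  \end{enumerate}
  If they hold, then $\A$ is a uniformly bounded $\Phi^*$-algebra and its order is unique.
\end{proposition}
\begin{proof}
  First note that $x\in\A$ is algebraic if $x-\lambda\Unit$ is invertible for uncountably many $\lambda\in\CC$.
  Indeed, these inverses are linearly dependent, and clearing denominators gives a non-zero polynomial
  that vanishes at $x$. Applied to $a-\I\lambda\Unit$ with $\lambda>0$, this proves that \ref{eqv:i} implies \ref{eqv:herm}.

  Assume \ref{eqv:herm}. By the previous Lemma~\ref{lemma:spectral}, $\A$ is uniformly bounded, and inverses of
  coercive elements and square roots of positive elements exist as polynomials in these elements.
  This gives \ref{eqv:sym}, hence also \ref{eqv:sqrt} and the final statement.
  Given $x\in\A$, write $x^*x=\sum_k\lambda_ke_k$ and put $y\coloneqq\sum_{\lambda_k\neq0}\lambda_k^{-1}e_k$.
  Then $xe_k=0$ whenever $\lambda_k=0$, so $x(yx^*)x=x$ and \ref{eqv:reg} holds. Moreover, $x+x^*\le\mu\Unit$ for
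  some $\mu>0$. For $\lambda>\mu$, both $(x-\lambda\Unit)^*(x-\lambda\Unit)$ and $(x-\lambda\Unit)(x-\lambda\Unit)^*$
  are at least $\lambda(\lambda-\mu)\Unit$ and thus invertible. So $x-\lambda\Unit$ is invertible, which yields \ref{eqv:alg}.

  Clearly \ref{eqv:alg} implies \ref{eqv:herm}, and \ref{eqv:sym} implies \ref{eqv:i} because
  $u\coloneqq a\pm\I\Unit$ fulfils $u^*u=uu^*=\Unit+a^2$. The same identity shows that $uy=0$ implies $y^*y\le0$,
  hence $y=0$. If $\A$ is regular and $ubu=u$, it follows that $bu=\Unit$. Likewise $u^*$ has a left inverse,
  so \ref{eqv:reg} implies \ref{eqv:i}.

  Finally, assume \ref{eqv:sqrt} and let $a\in\A_\Herm$. The square roots $b_\lambda$ of $a^2+\lambda\Unit$ with
  $\lambda>0$ lie in the commutative algebra $\{a^2\}''$ and satisfy a relation $\sum_{k=1}^rc_kb_{\lambda_k}=0$
  with distinct $\lambda_k$ and non-zero $c_k$. The product of the elements $\sum_k\pm c_kb_{\lambda_k}$ over all
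  choices of signs is a polynomial in the $b_{\lambda_k}^2$, hence equal to $\pi(a^2)$, where the polynomial $\pi$
  is the product of the functions $t\mapsto\sum_k\pm c_k\sqrt{t+\lambda_k}$ on ${]0,\infty[}$. These functions are
  analytic and non-zero, because their summands have different branch points. So $\pi\neq0$ and $\pi(a^2)=0$,
  which proves \ref{eqv:herm}.
\end{proof}

There is little room for finitely generated examples of infinite dimension:

\begin{proposition} \label{proposition:finite}
  Let $\A$ be a finitely generated Archimedean ordered $^*$-algebra with the properties of
  Proposition~\ref{proposition:equivalence}. Then $\A$ is finite-dimensional if it is commutative,
  or complete in its $C^*$-norm, or generated by two projections, or if $\GK\A<2$.
\end{proposition}
\begin{proof}
  The first and the last case follow from the results quoted in Section~\ref{sec:preliminaries}, and the
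  second one from Baire's theorem. If $\A$ is generated by projections $p$ and $q$, then $z\coloneqq(p-q)^2$
  is central and algebraic, and $\Unit,p,q,pq$ span $\A$ over $\CC[z]$.
\end{proof}

\section{Junctions} \label{sec:junctions}
A \neu{triple} on a Hilbert space $\Hilb$ is a tuple $q=(q_1,q_2,q_3)$ of projections in $\Lin(\Hilb)$.
The unital algebra $\alg(q)$ generated by them is a $^*$-algebra. For a word $w=j_1\dots j_t$ in the letters
$1,2,3$, write $|w|\coloneqq t$ and $q_w\coloneqq q_{j_1}\cdots q_{j_t}$, with $q_\emptyset\coloneqq\Unit$.
For $X=(X_1,X_2,X_3)\in(\CC^{n\times n})^3$, the corresponding \neu{pencil} is the operator
\begin{equation}
  L_q(X)\coloneqq q_1\otimes X_1+q_2\otimes X_2+q_3\otimes X_3
\end{equation}
on $\Hilb\otimes\CC^n$. The indices $i,j,l$ always range over $\{1,2,3\}$.

\begin{definition}
  A \neu{junction} $\JK=(K,p,\kappa)$ consists of a finite-dimensional Hilbert space $K$, a triple $p$ on $K$, and
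  orthonormal vectors $\kappa_1,\kappa_2,\kappa_3\in K$, the \neu{ports}, such that $p_j\kappa_j=0$ for all $j$.
  Write $e_j\coloneqq\kappa_j\kappa_j^*$. For every triple $q$ on a Hilbert space $\Hilb$, define the triple
  $p\circ q$ on $K\otimes\Hilb$ by
  \begin{equation}
    (p\circ q)_j\coloneqq p_j\otimes\Unit+e_j\otimes q_j\,.
  \end{equation}
  The \neu{composition} of $\JK$ with a junction $\JK'=(K',p',\kappa')$ is the junction $\JK\circ\JK'$ with space
  $K\otimes K'$, triple $p\circ p'$ and ports $\kappa_j\otimes\kappa_j'$.
\end{definition}
The operators $(p\circ q)_j$ are projections because $p_je_j=0$, and one has $(p\circ p')\circ q=p\circ(p'\circ q)$.
Multiplying out gives
\begin{equation} \label{eq:expansion}
  (p\circ q)_w=\sum_{w=u_0j_1u_1\dots j_ru_r}p_{u_0}e_{j_1}p_{u_1}\cdots e_{j_r}p_{u_r}\otimes q_{j_1}\cdots q_{j_r}\,,
\end{equation}
where the sum runs over all ways to select $r\ge0$ positions in $w$, and $u_0,\dots,u_r$ are the possibly
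empty words in between. Three properties of junctions will control growth, algebraicity and infinite dimension,
respectively:

\begin{definition}
  Let $\JK=(K,p,\kappa)$ be a junction.
  \begin{enumerate}
    \item Its \neu{separation} $\sep\JK\in\NN\cup\{\infty\}$ is the infimum of the lengths of all words $w$
      for which $\kappa_j^*p_w\kappa_l\neq0$ for some $j\neq l$.
    \item It is \neu{$n$-opaque} if $\kappa_j^*L_p(X)^t\kappa_l=0$ for all $X\in(\CC^{n\times n})^3$,
      all $t\in\NN_0$ and all $j\neq l$.
    \item It is \neu{generating} if $\Lin(K)\otimes\Unit\subseteq\alg(p\circ q)$ for every triple $q$.
  \end{enumerate}
\end{definition}
An $n$-opaque junction is $n'$-opaque for all $n'\le n$. By homogeneity in $X$, being $n$-opaque is equivalent to
\begin{equation} \label{eq:opaque}
  \kappa_j^*\big(\Unit-L_p(X)\big)^{-1}\kappa_l=0\quad\text{for $j\neq l$ and all $X\in(\CC^{n\times n})^3$ near $0$.}
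\end{equation}
If $\JK$ is generating, then $\alg(p\circ q)$ contains all $e_j\otimes q_j$, and therefore
\begin{equation} \label{eq:generating}
  \alg(p\circ q)=\Lin(K)\otimes\alg(q)\,.
\end{equation}
The other two properties confine certain elements of this algebra to the subspace
\begin{equation}
  \V(\JK,q)\coloneqq\Lin(K)\otimes\lin\{\Unit,q_1,q_2,q_3\}\,,
\end{equation}
whose dimension is at most $4(\dim K)^2$, no matter what $q$ is:

\begin{lemma} \label{lemma:confinement}
  Let $\JK=(K,p,\kappa)$ be a junction and $q$ a triple. Then $(p\circ q)_w\in\V(\JK,q)$ for all words with
  $|w|\le\sep\JK$. If $\JK$ is $n$-opaque, then $L_{p\circ q}(X)^t\in\V(\JK,q)\otimes\CC^{n\times n}$ for all
  $X\in(\CC^{n\times n})^3$ and all $t\in\NN_0$.
\end{lemma}
\begin{proof}
  Let $|w|\le\sep\JK$. A term of \eqref{eq:expansion} with $j_s\neq j_{s+1}$ for some $s$ vanishes because
  $|u_s|<\sep\JK$. In all other terms, $q_{j_1}\cdots q_{j_r}$ is $\Unit$ or one of the $q_j$.

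  For the second claim, write $L_{p\circ q}(X)=L+M_1+M_2+M_3$ with $L\coloneqq L_p(X)$ and
  $M_j\coloneqq e_j\otimes q_j\otimes X_j$. Its $t$-th power is a sum of products
  $L^{t_0}M_{j_1}L^{t_1}\cdots M_{j_r}L^{t_r}$. Opacity gives $M_jL^sM_l=0$ for $j\neq l$ and all $s\in\NN_0$.
  So again only terms with $j_1=\dots=j_r$ remain.
\end{proof}

For a polynomial $f$ in three non-commuting variables, let $[f]_t$ be its homogeneous component of degree $t$.

\begin{proposition} \label{proposition:algebraic}
  For every polynomial $f\in\CC\langle x_1,x_2,x_3\rangle$ without constant term there is an $n\in\NN$ such that
  \begin{equation}
    [f^s]_t(p\circ q)\in\V(\JK,q)
  \end{equation}
  holds for all $s,t\in\NN_0$, all $n$-opaque junctions $\JK=(K,p,\kappa)$ and all triples $q$.
  In particular, $f(p\circ q)$ is then algebraic.
\end{proposition}
\begin{proof}
  Write $f=\sum_{1\le|w|\le d}f_wx_w$ with $d\in\NN$. Let $n$ be the number of words of length less than $d$,
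  and label the standard basis of $\CC^n$ as $(\delta_u)_{|u|<d}$. For $z\in\CC$ define $X(z)$ by
  \begin{equation*}
    X_j(z)\,\delta_u\coloneqq\delta_{ju}+zf_{ju}\,\delta_\emptyset\,,
  \end{equation*}
  where $\delta_{ju}\coloneqq0$ if $|ju|=d$. For a word $w=j_1\dots j_t$, the number
  $\delta_\emptyset^*X_{j_1}(z)\cdots X_{j_t}(z)\delta_\emptyset$ is the sum of $z^sf_{w_1}\cdots f_{w_s}$ over all
  factorizations $w=w_1\dots w_s$ into words of length between $1$ and $d$. Therefore
  \begin{equation*}
    \delta_\emptyset^*\,L_{p\circ q}\big(X(z)\big)^t\,\delta_\emptyset=\sum\nolimits_{s=0}^tz^s\,[f^s]_t(p\circ q)\,.
  \end{equation*}
  By the previous Lemma~\ref{lemma:confinement}, the left-hand side lies in $\V(\JK,q)$ for all $z$, hence so do
  the coefficients on the right. For $s>t$ one has $[f^s]_t=0$. Summing over $t$ shows that all powers of
  $f(p\circ q)$ lie in the finite-dimensional space $\V(\JK,q)$.
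\end{proof}

All three properties behave well under composition. For the estimate of the growth it is essential that,
in the second statement, the opacity required of $\JK'$ does not depend on $\JK$:

\begin{proposition} \label{proposition:composition}
  Let $\JK=(K,p,\kappa)$ and $\JK'=(K',p',\kappa')$ be junctions, then the following holds:
  \begin{enumerate}
    \item $\sep(\JK\circ\JK')\ge(\sep\JK)(\sep\JK')$.
    \item If $\JK'$ is $3n$-opaque, then $\JK\circ\JK'$ is $n$-opaque.
    \item If $\JK$ and $\JK'$ are generating, then so is $\JK\circ\JK'$.
  \end{enumerate}
\end{proposition}
\begin{proof}
  Assume that $(\kappa_j\otimes\kappa_j')^*(p\circ p')_w(\kappa_l\otimes\kappa_l')\neq0$ with $j\neq l$.
  By \eqref{eq:expansion} there is a factorization of $w$ such that, with $j_0\coloneqq j$ and $j_{r+1}\coloneqq l$,
  \begin{equation*}
    \Big(\prod\nolimits_{s=0}^r\kappa_{j_s}^*p_{u_s}\kappa_{j_{s+1}}\Big)\,
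    (\kappa_j')^*p'_{j_1}\cdots p'_{j_r}\kappa_l'\neq0\,.
  \end{equation*}
  Let $c$ be the number of $s\in\{0,\dots,r\}$ with $j_s\neq j_{s+1}$. Each of these has $|u_s|\ge\sep\JK$,
  so $|w|\ge c\sep\JK$. The last factor is non-zero only if $r\ge1$, $j_1\neq j_0$ and $j_r\neq j_{r+1}$.
  After merging equal neighbours, $p'_{j_1}\cdots p'_{j_r}$ thus is a product of $c-1$ projections.
  So $c-1\ge\sep\JK'$, which proves the first statement.

  For the second one, let $X\in(\CC^{n\times n})^3$ be near $0$ and let $V\colon\CC^3\to K$ be the isometry with
  $V\varepsilon_i=\kappa_i$. Then $L_{p\circ p'}(X)=L_p(X)+VMV^*$ with $M\coloneqq\sum_iE_{ii}\otimes p_i'\otimes X_i$.
  The operator $\Gamma\coloneqq V^*(\Unit-L_p(X))^{-1}V$ acts on $\CC^3\otimes\CC^n$ only.
  Up to the order of the tensor factors, one therefore has
  \begin{equation*}
    \Gamma M=L_{p'}(Y)\quad\quad\text{with}\quad\quad Y_i\coloneqq\Gamma(E_{ii}\otimes X_i)\in\CC^{3n\times3n}\,.
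  \end{equation*}
  As $\JK'$ is $3n$-opaque, \eqref{eq:compressed} gives
  \begin{equation*}
    (\kappa_j')^*\,V^*\big(\Unit-L_{p\circ p'}(X)\big)^{-1}V\,\kappa_l'
    =\Big((\kappa_j')^*\big(\Unit-L_{p'}(Y)\big)^{-1}\kappa_l'\Big)\,\Gamma=0
  \end{equation*}
  for $j\neq l$. Taking the entry between $\varepsilon_j$ and $\varepsilon_l$ yields \eqref{eq:opaque} for $\JK\circ\JK'$.

  The third statement follows by applying \eqref{eq:generating} twice to $p\circ(p'\circ q)$.
\end{proof}

\section{Junctions from Clifford Algebras} \label{sec:clifford}
It remains to find junctions that are both generating and $n$-opaque. The idea is that many anticommuting
operators are needed to connect the ports, whereas an $n\times n$ matrix has room for only $n^2$ linear
combinations of them.

Fix $n\in\NN$ and put $\ell\coloneqq n^2+3$ and $N\coloneqq4\ell$. Let $S\coloneqq\Lambda(\CC^{2\ell})$ be the
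exterior algebra with its usual inner product and creation operators $a_1^*,\dots,a_{2\ell}^*$.
Denote the $N$ Hermitian operators $a_r+a_r^*$ and $\I(a_r-a_r^*)$ by $\gamma_1,\dots,\gamma_N$.
They square to $\Unit$, anticommute pairwise and generate $\Lin(S)$, and each of them changes the degree in $S$ by $\pm1$.
Let $\Cl_d$ be the span of all products of at most $d$ of the $\gamma_\mu$, and choose unit vectors
$\Omega_j\in S$ of degree $(j-1)\ell$. Then
\begin{equation} \label{eq:degree}
  \Omega_j^*\,c\,\Omega_l=0\quad\quad\text{for all $c\in\Cl_{n^2+2}$ and $j\neq l$.}
\end{equation}

The \neu{core} is the space $K_0\coloneqq\CC^N\otimes\CC^2\otimes S$, of dimension $b(n)\coloneqq8\ell\,4^\ell$.
Let $\delta_1,\dots,\delta_N$ be the standard basis of $\CC^N$ and $D_\mu\coloneqq\delta_\mu\delta_\mu^*$.
Choose distinct angles $\theta_1,\dots,\theta_N\in{]0,\pi/2[}$ and define two orthogonal unit vectors of
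$\CC^N\otimes\CC^2$ by
\begin{equation}
  \varphi\coloneqq\frac{1}{\sqrt{2N}}\sum\nolimits_{\mu=1}^N\delta_\mu\otimes(\varepsilon_1+\varepsilon_2)
  \quad\quad\text{and}\quad\quad
  \psi\coloneqq\frac{1}{\sqrt2}\,\delta_1\otimes(\varepsilon_1-\varepsilon_2)\,.
\end{equation}
The core carries the triple $p^0$ given by
\begin{equation}
  p^0_1\coloneqq\Unit\otimes E_{11}\otimes\Unit\,,\quad
  p^0_2\coloneqq\sum_{\mu=1}^ND_\mu\otimes
  \begin{pmatrix}
    \cos^2\theta_\mu&\gamma_\mu\cos\theta_\mu\sin\theta_\mu\\
    \gamma_\mu\cos\theta_\mu\sin\theta_\mu&\sin^2\theta_\mu
  \end{pmatrix},\quad
  p^0_3\coloneqq\varphi\varphi^*\otimes\Unit\,.
\end{equation}
The three vectors $\eta_j\coloneqq\psi\otimes\Omega_j$ are orthonormal and lie in the kernel of $p^0_3$.

\begin{lemma} \label{lemma:core}
  One has $\eta_j^*L_{p^0}(X)^t\eta_l=0$ for all $X\in(\CC^{n\times n})^3$, all $t\in\NN_0$ and all $j\neq l$.
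\end{lemma}
\begin{proof}
  By homogeneity it suffices to show $\eta_j^*(\Unit-L_{p^0}(X))^{-1}\eta_l=0$ for $X$ near $0$.
  The operator $L\coloneqq p^0_1\otimes X_1+p^0_2\otimes X_2$ lies in the finite-dimensional unital algebra
  \begin{equation*}
    \bigoplus\nolimits_{\mu=1}^ND_\mu\otimes\CC^{2\times2}\otimes\lin\{\Unit,\gamma_\mu\}\otimes\CC^{n\times n}\,,
  \end{equation*}
  and so does $G\coloneqq(\Unit-L)^{-1}$. Consequently $\xi^*G\,\xi'\in\Cl_1\otimes\CC^{n\times n}$ for all
  $\xi,\xi'\in\CC^N\otimes\CC^2$. Formula \eqref{eq:resolvent} with $V=\varphi$ and $M=X_3$ gives
  \begin{equation} \label{eq:core}
    \psi^*\big(\Unit-L_{p^0}(X)\big)^{-1}\psi
    =\psi^*G\psi+(\psi^*G\varphi)\,X_3\,(\Unit-\Gamma X_3)^{-1}\,(\varphi^*G\psi)
  \end{equation}
  with $\Gamma\coloneqq\varphi^*G\varphi$. Regard $\Gamma$ as an $n\times n$ matrix over $\Lin(S)$. Its entries are,
  up to multiples of $\Unit$, elements $u_1,\dots,u_{n^2}$ of $\lin\{\gamma_1,\dots,\gamma_N\}$.
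  All $u_ru_s+u_su_r$ are scalars, including the case $r=s$. The unital algebra $\mathcal{U}$ generated by the $u_r$
  is therefore spanned by their products with strictly increasing indices, so $\mathcal{U}\subseteq\Cl_{n^2}$.
  As $(\Unit-\Gamma X_3)^{-1}\in\mathcal{U}\otimes\CC^{n\times n}$, the operator \eqref{eq:core} lies in
  $\Cl_{n^2+2}\otimes\CC^{n\times n}$, and \eqref{eq:degree} completes the proof.
\end{proof}

A junction is obtained by attaching a path to each $\eta_j$. These paths provide the ports and make the
separation comparable to the dimension:

\begin{example} \label{example:junction}
  Let $n,k\in\NN$ and put $h_1\coloneqq h_2\coloneqq2k+1$ and $h_3\coloneqq2k$. Let $K$ be the orthogonal sum of $K_0$
  and a space with orthonormal basis $\zeta_{j,r}$, where $1\le r\le h_j$, and put $\zeta_{j,0}\coloneqq\eta_j$.
  Operators on a subspace of $K$ are extended by zero. For $1\le r\le h_j$ let
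  \begin{equation}
    g_{j,r}\coloneqq\tfrac12(\zeta_{j,r-1}+\zeta_{j,r})(\zeta_{j,r-1}+\zeta_{j,r})^*\,,
  \end{equation}
  and define
  \begin{equation}
    p_1\coloneqq p^0_1+\sum_{j}\sum_{r\text{ even}}g_{j,r}\,,\quad\quad
    p_2\coloneqq p^0_2\,,\quad\quad
    p_3\coloneqq p^0_3+\sum_{j}\sum_{r\text{ odd}}g_{j,r}\,.
  \end{equation}
  Each $p_i$ is a sum of pairwise orthogonal projections; for $p_3$ this uses $p^0_3\eta_j=0$.
  The vectors $\kappa_j\coloneqq\zeta_{j,h_j}$ are orthogonal to $K_0$. By the parities of the $h_j$,
  both $\kappa_1$ and $\kappa_2$ are annihilated by $p_1$ and $p_2$, and $\kappa_3$ is annihilated by $p_3$.
  So $\JK(n,k)\coloneqq(K,p,\kappa)$ is a junction, and $\dim K=b(n)+6k+2$.
\end{example}

\begin{proposition} \label{proposition:junction}
  The junction $\JK(n,k)$ is $n$-opaque and generating, and $\sep\JK(n,k)\ge2k$.
  Moreover, the compressions of $\Unit,p_1,p_2,p_3$ to $K_0$ are linearly independent.
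\end{proposition}
\begin{proof}
  Let $\Pi_j$ be the projection onto $\lin\{\zeta_{j,0},\dots,\zeta_{j,h_j}\}$. The $\Pi_j$ are pairwise orthogonal.
  For $|w|\le2k$, the vector $p_w\kappa_l$ is a linear combination of the $\zeta_{l,r}$ with $r\ge h_l-|w|$.
  This gives the bound on the separation.

  Write $L_p(X)=L+M_1+M_2+M_3$, where $L\coloneqq L_{p^0}(X)$ and where $M_j=\Pi_jM_j\Pi_j$ collects the terms
  with $g_{j,r}$. The previous Lemma~\ref{lemma:core} shows that $\Pi_jL^s\Pi_l=0$ for all $s\in\NN_0$ and $j\neq l$.
  If $\Pi_jL_p(X)^t\Pi_l$ with $j\neq l$ is multiplied out, then every term contains such a factor.
  So $\JK(n,k)$ is $n$-opaque.

  Now let $q$ be any triple, $P\coloneqq p\circ q$ and $\B\coloneqq\alg(P)$, and identify $x\in\Lin(K)$ with $x\otimes\Unit$.
  From $p_1\kappa_2=0$, $p_2\kappa_1=0$ and $e_1e_2=0$ it follows that $P_1P_2=p_1p_2=p^0_1p^0_2$. So $\B$ contains
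  \begin{equation*}
    (p^0_1p^0_2)(p^0_1p^0_2)^*=\sum\nolimits_{\mu=1}^N\cos^2\theta_\mu\;D_\mu\otimes E_{11}\otimes\Unit\,,
  \end{equation*}
  and hence its spectral projections $D_\mu\otimes E_{11}\otimes\Unit$. Multiplying $p^0_1p^0_2$ from the left with these
  shows that $v_\mu\coloneqq D_\mu\otimes E_{12}\otimes\gamma_\mu$ and $v_\mu^*v_\mu=D_\mu\otimes E_{22}\otimes\Unit$
  lie in $\B$. The compression of $P_3$ to the core is $p^0_3+\frac12\sum_j\eta_j\eta_j^*$, and $D_1\eta_j=\eta_j$.
  For $\mu\neq\nu$ one thus has
  \begin{equation} \label{eq:offdiagonal}
    (D_\mu\otimes E_{\alpha\alpha}\otimes\Unit)\,P_3\,(D_\nu\otimes E_{\beta\beta}\otimes\Unit)
    =\frac{1}{2N}\,\delta_\mu\delta_\nu^*\otimes E_{\alpha\beta}\otimes\Unit\,.
  \end{equation}
  These elements generate $\Lin(\CC^N\otimes\CC^2)\otimes\Unit$, and together with the $v_\mu$ they generate $\Lin(K_0)$.
  So $\Lin(K_0)\subseteq\B$.

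  The remaining basis vectors can be added one at a time. Assume that $\Lin(K')\subseteq\B$ for a subspace $K'$
  containing $\zeta\coloneqq\zeta_{j,r-1}$, where $1\le r\le h_j$. Put $i\coloneqq1$ if $r$ is even and $i\coloneqq3$
  otherwise. As $\zeta$ is orthogonal to all ports,
  \begin{equation*}
    P_i\,\zeta\zeta^*=p_i\,\zeta\zeta^*=\tfrac12(\zeta+\zeta_{j,r})\zeta^*\,.
  \end{equation*}
  So $\B$ contains $\zeta_{j,r}\zeta^*$ and its adjoint, hence $\Lin(K'+\CC\zeta_{j,r})$.
  By induction $\Lin(K)\subseteq\B$, i.e.\ $\JK(n,k)$ is generating.

  Finally, assume that $\lambda_0\Unit+\sum_i\lambda_ip_i$ compresses to $0$ on $K_0$. The blocks in
  \eqref{eq:offdiagonal} give $\lambda_3=0$, the $E_{12}$-component then gives $\lambda_2=0$,
  and $\lambda_0=\lambda_1=0$ follows.
\end{proof}

\section{A Finitely Generated $\Phi^*$-Algebra} \label{sec:main}
Composing infinitely many of these junctions, with slowly increasing opacity, gives the main result:

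\begin{theorem} \label{theorem:main}
  There are three projections $P_1,P_2,P_3$ on a separable Hilbert space such that the unital $^*$-algebra $\A$
  generated by them has the following properties:
  \begin{enumerate}
    \item Every element of $\A$ is algebraic. \label{main:alg}
    \item $\A$ is infinite-dimensional and simple. \label{main:simple}
    \item With the operator order, $\A$ is a symmetric and regular $\Phi^*$-algebra in which all positive
      elements have square roots, and this order is unique. \label{main:order}
    \item $\GK\A=2$. \label{main:growth}
  \end{enumerate}
\end{theorem}
\begin{proof}
  For $m\in\NN$ put $k_m\coloneqq m+b(1)$ and let $n_m$ be the largest $n\in\NN$ with $b(n)\le k_m$, so $n_m\to\infty$.
  Let $\JK_m=(K_m,p^{(m)},\kappa^{(m)})$ be the junction $\JK(n_m,k_m)$ of Example~\ref{example:junction}.
  Then $\dim K_m\le8k_m$. Define
  \begin{equation*}
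    \JH_m\coloneqq\JK_1\circ\dots\circ\JK_m\,,\quad\quad
    H_m\coloneqq K_1\otimes\dots\otimes K_m\quad\quad\text{and}\quad\quad
    T_m\coloneqq\prod\nolimits_{r=1}^m2k_r\,.
  \end{equation*}
  By Propositions~\ref{proposition:composition} and \ref{proposition:junction}, $\JH_m$ is generating,
  it is $n$-opaque whenever $3n\le n_m$, and
  \begin{equation} \label{eq:sizes}
    \sep\JH_m\ge T_m\quad\quad\text{and}\quad\quad\dim H_m\le4^m\,T_m\,.
  \end{equation}

  Choose a unit vector in every $K_r$. For $m\in\NN_0$ let $\Hilb_m$ be the infinite Hilbert tensor product of the
  $K_r$ with $r>m$ along these vectors, so $\Hilb_{m-1}=K_m\otimes\Hilb_m$. On $\Hilb_m$ define
  \begin{equation}
    Q_j^{(m)}\coloneqq\sum_{r>m}e_j^{(m+1)}\otimes\dots\otimes e_j^{(r-1)}\otimes p_j^{(r)}\otimes\Unit\,.
  \end{equation}
  The summands are pairwise orthogonal projections because $p_j^{(r)}e_j^{(r)}=0$, so the sum converges strongly to a
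  projection. These triples fulfil $Q^{(m-1)}=p^{(m)}\circ Q^{(m)}$. Put $P\coloneqq Q^{(0)}$ and $\A\coloneqq\alg(P)$.
  For every $m\in\NN$, the triple $P$ then is the composition of the triple of $\JH_m$ with $Q^{(m)}$.
  By \eqref{eq:generating},
  \begin{equation} \label{eq:selfsimilar}
    \A=\Lin(H_m)\otimes\alg\big(Q^{(m)}\big)\,.
  \end{equation}
  So $\A$ is infinite-dimensional and contains $\V_m\coloneqq\V(\JH_m,Q^{(m)})$.

  Up to a multiple of $\Unit$, every element of $\A$ is of the form $f(P)$ with a polynomial $f$ without constant term.
  Take $n$ as in Proposition~\ref{proposition:algebraic} and $m$ with $3n\le n_m$. Then all powers of $f(P)$ lie in $\V_m$,
  which proves \ref{main:alg}. Proposition~\ref{proposition:equivalence} now gives \ref{main:order}.

  Next let $x\in\A\setminus\{0\}$ and choose $m$ such that $x$ is a linear combination of $P_w$ with $|w|\le T_m$.
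  Lemma~\ref{lemma:confinement} and \eqref{eq:sizes} show that $x\in\V_m$. So some entry of $x$ with respect to $H_m$ is
  $y=\lambda_0\Unit+\sum_i\lambda_iQ_i^{(m)}$ with $(\lambda_0,\dots,\lambda_3)\neq0$. Vectors $\xi,\xi'$ in the core of
  $K_{m+1}$ are orthogonal to the ports, so
  \begin{equation*}
    \xi^*y\,\xi'=\xi^*\Big(\lambda_0\Unit+\sum\nolimits_i\lambda_ip_i^{(m+1)}\Big)\xi'\cdot\Unit\,.
  \end{equation*}
  By the last part of Proposition~\ref{proposition:junction}, this scalar is non-zero for suitable $\xi,\xi'$.
  Thus some entry of $x$ with respect to $H_{m+1}$ is a non-zero multiple of $\Unit$.
  As $\Lin(H_{m+1})\otimes\Unit\subseteq\A$ by \eqref{eq:selfsimilar}, the ideal generated by $x$ contains $\Unit$.
  This completes the proof of \ref{main:simple}.

  Finally, let $m\ge2$ and $T_{m-1}<T\le T_m$. Then $\A_T\subseteq\V_m$ by Lemma~\ref{lemma:confinement},
  and \eqref{eq:sizes} yields
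  \begin{equation*}
    \dim\A_T\le4\,(\dim H_m)^2\le4\cdot16^m\,T_m^2\le4\cdot16^m\,(2k_m)^2\,T^2\,.
  \end{equation*}
  The logarithm of the factor in front of $T^2$ grows at most linearly in $m$, while $T>(m-1)!$.
  So $\GK\A\le2$, and equality holds by Proposition~\ref{proposition:finite}.
\end{proof}

The algebra $\A$ thus has all the order and algebraic properties that characterize \textit{Su}$^*$-algebras among the
uniformly complete ones, and all inverses, roots and absolute values are polynomials in three fixed generators.
Proposition~\ref{proposition:finite} shows that the numbers $3$ and $2$ in the theorem are optimal.

\section{Regular, Nil and Jordan Algebras} \label{sec:consequences}
In the following, $\A$ is the algebra constructed in Theorem~\ref{theorem:main}. An algebra is
\neu{locally finite-dimensional} if all its finitely generated subalgebras are finite-dimensional.
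As $\A$ is a regular $^*$-algebra of bounded operators, the question of Mori is answered:

\begin{corollary}
  There is a simple unital $R^*$-algebra that is not locally finite-dimensional.
\end{corollary}

A simple unital algebra is as far from being nil as possible. Nevertheless, Proposition~\ref{proposition:algebraic}
controls the homogeneous components separately, and this produces a nil algebra:

\begin{corollary}
  There is an infinite-dimensional complex algebra without unit that has three generators and Gelfand--Kirillov
  dimension $2$, and in which every element is nilpotent.
\end{corollary}
\begin{proof}
  Let $\mathcal{N}\coloneqq\bigoplus_{t\ge1}\A_t/\A_{t-1}$ be the augmentation ideal of the associated graded algebra.
  It is generated by the classes $\bar P_j\in\A_1/\A_0$, and the products of at most $T$ of them span a space of dimension
  $\dim\A_T-1$. So $\mathcal{N}$ is infinite-dimensional and $\GK\mathcal{N}=2$. Every element of $\mathcal{N}$ is
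  $f(\bar P)$ for a polynomial $f$ without constant term. By Proposition~\ref{proposition:algebraic} there is an $m$ such that
  $[f^s]_t(P)\in\V_m$ for all $s,t$, and $\V_m\subseteq\A_{t_0}$ for some $t_0$. The component of $f(\bar P)^s$ in degree $t$
  is the class of $[f^s]_t(P)$ in $\A_t/\A_{t-1}$. It vanishes for $t<s$ and for $t>t_0$, hence $f(\bar P)^{t_0+1}=0$.
\end{proof}

The Kurosh problem also has a negative answer for the observables alone. Recall that a real Jordan algebra is
\neu{formally real} if a sum of squares vanishes only when all its summands do.

\begin{corollary}
  There is an infinite-dimensional formally real Jordan algebra that is generated by its unit and three idempotents,
  and in which every element is a finite linear combination of pairwise orthogonal idempotents.
\end{corollary}
\begin{proof}
  Let $\mathcal{J}\subseteq\A_\Herm$ be the real Jordan algebra generated by $\Unit,P_1,P_2,P_3$ under the product
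  $(ab+ba)/2$. It is formally real, and it contains all real polynomials in its elements, hence their spectral
  projections from Lemma~\ref{lemma:spectral}. If $\mathcal{J}$ had a finite basis $b_1,\dots,b_d$, then all
  $b_rb_s+b_sb_r$ would be linear in this basis. The products of the $b_r$ with strictly increasing indices
  would then span $\A$, which is impossible.
\end{proof}

In physical terms, $P_1,P_2,P_3$ are three yes-no observables of a system with infinitely many states such that
every Hamiltonian which is a polynomial in them has only finitely many energy levels.
Two questions are not decided here: whether such an algebra can be finitely presented, and whether the norm closure of a
finitely generated $R^*$-algebra can fail to be an AF algebra.

\end{document}
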